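\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\step}[1]{\vskip.2cm\noindent{\bf #1}}

\begin{document}

\title{\bf Huge Multiway Tables with a Subquadratic Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The existence of a huge $l\times m\times n$ table with given line-sums, with $n$
in binary and any number of layer types, is fixed-parameter tractable in $l$ and $m$.
The known running times have exponent at least quadratic in $lm$.
We give a deterministic algorithm with parameter dependence
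$2^{O((lm)^{3/2}\log^{5/2}(lm))}$. It applies to all huge $n$-fold integer programs
with a totally unimodular local block. In particular, integer programs with $r$
equations, constant coefficients and arbitrary bounds on the variables can be
decided in time $2^{O(r^{3/2}\log^{5/2}r)}$ times a polynomial. This refutes the
ILP Hypothesis of Rohwedder and W\c{e}grzycki.
\end{abstract}

\section{Introduction}

A threeway table with line-sums $e,f,g$ is a point of the set
$$\Big\{x\in\Z_+^{l\times m\times n}\ :\ \sum_i x_{i,j,k}=e_{j,k}\,,\
\sum_j x_{i,j,k}=f_{i,k}\,,\ \sum_k x_{i,j,k}=g_{i,j}\Big\}\ .$$
Testing whether such a point exists is NP-complete even when $l=3$ \cite{DO}, and takes
polynomial time when $l$ and $m$ are constants \cite{DHOW}. In the {\em huge}
version, introduced by Onn \cite{Onn1}, the $n$ layers of size $l\times m$ come in $t$
{\em types}. Layers of the same type share their row-sums and column-sums, and
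only their number is specified.

\vskip.2cm\noindent
{\bf Huge Table Problem.} The input lists, in binary, a matrix $g\in\Z_+^{l\times m}$
and triples $(e^k,f^k,n_k)$ for $k=1,\dots,t$. Decide whether $g$ is a sum of
$n=n_1+\cdots+n_t$ nonnegative integer matrices, $n_k$ of which have
column-sums $e^k$ and row-sums $f^k$.

\vskip.2cm
For fixed $l,m$, Onn \cite{Onn1} placed this problem in P when $t$ is fixed and in
NP$\,\cap\,$coNP when it is not. Onn and Sarrabezolles \cite{OS} then placed it in P for
variable $t$. It is fixed-parameter tractable in $l,m,t$ by \cite{Onn2}, and in $l,m$ alone
by \cite{KKLMO}. What remains is the dependence on $l$ and $m$.
To our knowledge, every known bound which is polynomial of fixed degree in
the rest of the input has exponent at least of order $(lm)^2$, even when all $n_k=1$.
We lower this exponent. Throughout, $\poly$ stands for a polynomial in the binary length of
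the input whose degree is an absolute constant, and all algorithms are deterministic.

\begin{theorem}\label{Tables}
For $l,m\geq2$ and any number of types, the huge table problem can be solved in time
$$2^{O\left((lm)^{3/2}\log^{5/2}(lm)\right)}\cdot\poly\ .$$
If a table exists, the algorithm finds one with at most $lm+1$ distinct layers of each type.
\end{theorem}

\vskip.3cm
The theorem is a case of a result on {\em huge $n$-fold integer programming}.
Here we are given integer matrices $A_1$ of size $r\times d$ and $A_2$ of size $s\times d$,
and a vector $b^0\in\Z^r$. Each type $k=1,\dots,t$ has a multiplicity $n_k\geq1$, a cost
$w^k\in\Z^d$, and a set of {\em bricks}
$$S^k\ :=\ \{z\in\Z^d\ :\ A_2z=b^k\,,\ l^k\leq z\leq u^k\}$$
with integer $b^k,l^k,u^k$. We must choose $n_k$ bricks from each $S^k$, repetitions allowed,
so that $A_1$ maps their sum to $b^0$ and their total cost is minimum.
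A solution is {\em presented compactly} by listing its distinct bricks with their multiplicities.

If all entries of $A_1,A_2$ are at most $\Delta$ in absolute value, the parameter dependence for
ordinary $n$-fold programs is $2^{O(rs^2)}(rs\Delta)^{O(r^2s+s^2)}$ \cite{CEHRW}, and for
huge ones it is $(rs\Delta)^{O(r^2s+rs^2)}$ \cite{KKLMO}. The term $r^2$ is
present already when $A_2=0$ \cite{EW}. When $A_2$ is a row of ones it can be avoided at
the price of a factor $t^{O(r)}$ \cite{JKPT,JOS2,Roh}.
For $A_2=0$, Chen, Mao and Zhang \cite{CMZ1,CMZ2} recently made the exponent of $\Delta$ linear
in $r$; they treat $r$ as a constant and do not optimize the factor depending on $r$ alone.
The new fixed-parameter algorithms for bin packing and integer cones \cite{JOS1,KK} allow
binary coefficients, but are doubly exponential in the dimension. We prove the following.

\begin{theorem}\label{NFold}
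Suppose that $A_2$ is totally unimodular and that the entries of $A_1$ are at most $\Delta\geq1$
in absolute value. Put
$$\kappa\ :=\ 2+s+r\log(2r\Delta)+\log\big(1+\max_k\|w^k\|_\infty\big)\ .$$
Then the huge $n$-fold program, with $d$ and $t$ variable, can be solved in time
$2^{O(\kappa^{3/2}\log\kappa)}\cdot\poly$. If it is feasible, the algorithm returns
an optimal solution presented compactly with at most $d+1$ distinct bricks of each type.
\end{theorem}

We close with some remarks. First, the case $A_2=0$ is of independent interest.
The {\em ILP Hypothesis} of Rohwedder and W\c{e}grzycki \cite{RW} asserts that for no
$\varepsilon>0$ can integer programs with $r$ equations, constant coefficients and
bounded variables be decided in time $2^{O(r^{2-\varepsilon})}\cdot\poly$.

\begin{corollary}\label{ILP}
If $A$ is an integer matrix with $r\geq2$ rows and entries of absolute value $r^{O(1)}$,
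then an integer solution of $Ax=b$, $l\leq x\leq u$ can be found, or shown not to exist,
in time $2^{O(r^{3/2}\log^{5/2}r)}\cdot\poly$. Hence the ILP Hypothesis is false.
\end{corollary}

By the equivalences in \cite{RW}, subquadratic exponents follow for binary closest string,
discrepancy minimization, set multicover and set multipacking, in the parameters used there.

Second, for tables of higher dimension the local block is not totally unimodular in general.
They are nevertheless covered when the line-sums inside the layers are moderate.
The multiplicities and the line-sums across the layers remain arbitrary.

\begin{corollary}\label{Multiway}
Let $d=m_1\cdots m_k\geq2$. The existence of a huge $m_1\times\cdots\times m_k\times n$ table
with given line-sums, those inside the layers being at most $\beta\geq1$, can be decided in time
$2^{O(\kappa^{3/2}\log\kappa)}\cdot\poly$, where $\kappa=d\log(2d\beta)$.
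\end{corollary}

Third, the costs enter $\kappa$. So for arbitrary binary costs, or for fixed $r$ and very
large $\Delta$, Theorem \ref{NFold} does not supersede the results quoted above.
We do not know whether the exponent $3/2$ can be lowered to $1+o(1)$.

\section{Proofs}

Everything will be deduced from the following statement.

\begin{theorem}\label{Core}
Let $T$ be block diagonal with $N$ columns, each block being totally unimodular with at most
$s$ rows. Let $B\in\Z^{r\times N}$ have entries of absolute value at most $\Delta_i\geq1$ in
row $i$. Let $D\geq s+2$ be an integer with $2^D>\prod_i(2D^2\Delta_i+1)$, and let
$$P\ :=\ \{x\in\R^N\ :\ Tx=b',\ l\leq x\leq u\}$$
with $b',l,u$ integer. Given $b$, in time $2^{O(D^{3/2}\log D)}\cdot\poly$ we can find a
{\em solution}, that is, an integer $x\in P$ with $Bx=b$, or assert that there is none.
\end{theorem}

The algorithm fixes more and more variables at values which are nearly those of an unknown
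solution. Its outline is shared with the fixed-dimension subset sum algorithm of Chen, Mao and
Zhang \cite{CMZ1}. Near the boundary, a supporting functional tells us which variables to fix.
In the interior, either a reserve of moves corrects the rounding of a fractional solution, or
a flat direction in the sense of Lenstra \cite{Len} is appended as a new equation. Short sums
bound the number of steps, and the work is charged to the total size of the sets of targets.

The difficulty when $D$ varies is that each round of fixing may multiply the error by a
polynomial in $D$, and $D$ such rounds lead back to a quadratic exponent. We accept this loss
only in rounds which remove $\sqrt D$ dimensions at once. In all other rounds, we show that
a good supporting functional can be located by a search in $\sqrt D$ dimensions, accurately enough
that the error grows only additively. Both kinds of rounds then cost $D^{O(D^{3/2})}$ in total.

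\vskip.3cm
We start with some tools. Write $|v|$ for the $\ell_1$-norm.
A {\em section} is a nonempty set $\{x:Tx=b',\ l'\leq x\leq u'\}$ with integer bounds $l',u'$.
A vector $g$ is {\em conformal} to $v$ if $g_iv_i>0$ whenever $g_i\neq0$.
For a set $F$ of variables, $L_F$ is the space of vectors in $\ker T$ supported on $F$.
A {\em circuit} is a primitive integer vector in $\ker T$ with minimal nonempty support.

\begin{proposition}\label{TU}{\bf (see \cite{Sch}).}
Sections are integer polytopes. Circuits are $\{0,\pm1\}$-vectors with at most $s+1$ nonzero
entries. Each $v\in\ker T$ is a positive combination of linearly independent circuits
conformal to $v$, and if $v$ is integer then it is a sum of circuits conformal to $v$.
For any basis of the columns of $T$ indexed by $F$, the fundamental circuits form a basis of
the lattice $L_F\cap\Z^N$, in which the coordinates of a vector are its nonbasic entries.
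\end{proposition}

The first lemma is a proximity argument in the manner of \cite{CGST}. The {\em slack} of
a point $x$ in a polytope, for an objective $c$, is the maximum of $c$ on the polytope minus $cx$.

\begin{lemma}\label{Exchange}
Let $P',P''$ be sections whose bounds differ by $e:=|l'-l''|+|u'-u''|$. For $x'\in P'$ and
$x''\in P''$ there is a vector $v$ with $|v|\leq De$, $x'+v\in P''$ and $x''-v\in P'$, which
is integer if $x',x''$ are. If $x''$ maximizes an objective on $P''$, then the slack of $x'+v$ in
$P''$ is at most that of $x'$ in $P'$.
\end{lemma}

\begin{proof}
Write $x''-x'=\sum\lambda_gg$ with conformal circuits $g$ and positive coefficients,
which we take integer if $x',x''$ are integer. Consider $v=\sum\lambda'_gg$ with
$0\leq\lambda'_g\leq\lambda_g$. In a coordinate with $x''_i>x'_i$, the required bounds hold
as soon as $v_i\geq a_i:=\max\{0,\,l''_i-x'_i,\,x''_i-u'_i\}$. Here $a_i\leq x''_i-x'_i$
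and $a_i\leq|l'_i-l''_i|+|u'_i-u''_i|$. Coordinates with $x''_i<x'_i$ are symmetric.
Meeting these demands one at a time gives $\sum\lambda'_g\leq e$.
The last assertion follows from $c(x''-(x'+v))=c((x''-v)-x')$.
\end{proof}

A {\em move of $F$} is a nonzero integer vector $g\in L_F$ with $|g|\leq D$. Let $W_F(k)$ be
the set of sums of at most $k$ moves of $F$. It contains all integer $v\in L_F$ with $|v|\leq k$.
The vectors of $W_F(2D)\cap\ker B$ are the {\em short relations}, and $V_F$ is their linear span.

A set of moves is {\em dissociated} if the sums of its subsets have distinct images under $B$.
Let $\delta(F)$ be the largest size of a dissociated set of moves of $F$. The pigeonhole
principle, used as in \cite{ES}, gives $\delta(F)<D$. If $H$ is a maximal
dissociated subset of some family of moves of $F$, then
\begin{equation}\label{Span}
\begin{array}{c}
\mbox{each member of the family differs from a}\\
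\mbox{$\{0,\pm1\}$-combination of $H$ by a short relation.}
\end{array}
\end{equation}
Given a matrix $M$ with $MV_F=0$ and a row vector $\theta$, let $\|\theta\|_F$ be the maximum of
$|\theta Mg|$ over the moves $g$ of $F$, or $0$ if there are none. This is a seminorm,
and $|\theta Mv|\leq\|\theta\|_F|v|$ for $v\in L_F$. Put
$$p:=100D^5\ ,\qquad \tau:=\lceil\sqrt D\,\rceil\ .$$

\begin{lemma}\label{Moves}
Let $MV_F=0$ and $F'\subseteq F$.
\begin{enumerate}
\item
The set $MW_F(k)$ has at most $(2k+1)^D$ elements. For integers $k\geq D$ and $\lambda\geq1$,
the set $MW_F(\lambda k)$ is covered by $(p\lambda)^D$ translates of $MW_F(k)$.
\item
If $g_1,\dots,g_a$ are moves of $F$ and each term of the sequence
$$|\theta Mg_1|,\ \dots,\ |\theta Mg_a|,\ \|\theta\|_{F'}$$
exceeds $D$ times the next, then $\delta(F')\leq\delta(F)-a$.
\item
There are moves $h_1,\dots,h_\rho$ of $F$ with $\rho\leq\delta(F)-\delta(F')$, called a
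{\em complement} of $F'$, such that each move of $F$ differs by a short relation from a
vector in $\sum\epsilon_ih_i+W_{F'}(D)$ for some $\epsilon\in\{0,\pm1\}^\rho$. Consequently
$\dim(L_F/V_F)\leq\delta(F)$ and $\dim ML_F-\dim ML_{F'}\leq\delta(F)-\delta(F')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $H$ be a maximal dissociated set of moves of $F$. By \eqref{Span}, each element of
$MW_F(k)$ is an integer combination $\sum_{h\in H}a_hMh$ with $|a_h|\leq k$. Conversely, all such
combinations with $|a_h|\leq k/D$ lie in $MW_F(k)$. Both claims follow.

(2) Add $g_a,\dots,g_1$, in this order, to a largest dissociated set of moves of $F'$.
If some $g_i$ could not be added, it would differ by a short relation from a
$\{0,\pm1\}$-combination of fewer than $D$ earlier moves. Applying $\theta M$ rules this out.

(3) As long as some move $g$ of $F$ has $Bg$ outside all sets
$B(\sum\epsilon_ih_i+W_{F'}(D))$, take it as the next $h_i$. These moves extend
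any dissociated set of moves of $F'$, which bounds $\rho$. At the end, the relations
obtained have at most $1+\rho+D\leq2D$ terms. For the bound on $\dim(L_F/V_F)$ take $F'=\emptyset$.
\end{proof}

All these objects are computable. The moves of $F$, possibly subject to bounds on their entries,
and likewise the short relations, are described by the paths in an acyclic graph of size
$D^{O(D)}N$. Its states record the current variable, the number of moves and the norm used so far,
and the partial sums under $B$ and under the current block of $T$.
By dynamic programming we can list one move for each of the fewer than $2^D$ possible images
under $B$. Keeping the affine hull of the paths into each state also gives a basis of $V_F$.
Moves with equal images under $B$ have equal images under $M$. So the list suffices for
computing complements, the seminorm $\|\cdot\|_F$, and the sets $MW_F(k)$.

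\vskip.2cm
Next, let $x$ be an integer point of a section $P'$ in which the variables outside $F$ are
fixed. A move $g$ is {\em available} if $x+g\in P'$. To {\em reserve} it is to replace
$P'$ by the section $P'\cap(P'-g)$, which still contains $x$. A {\em round} reserves available
moves one at a time, keeping the moves of this round distinct and dissociated,
until no further move qualifies.

\begin{lemma}\label{Reserve}
Let $J$ rounds lead from $P'$ to $P''$. Let $\Gamma$ be the set of moves still available,
and let $F''$ be the set of variables which are not constant on $P''$.
\begin{enumerate}
\item
The bounds of $P'$ and $P''$ differ by at most $D^2J$. Each subsum $z$ of the reserved moves
satisfies $|z|\leq D^2J$ and $P''+z\subseteq P'$.
\item
For every round, each $g\in\Gamma$ differs by a short relation from a $\{0,\pm1\}$-combination of
the moves of that round.
\item
Each move of $F''$ is a signed sum of at most $3D^2$ members of $\Gamma$.
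\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by induction. Part (2) follows from \eqref{Span}, since $g$ was available at the
end of every round. For (3), Proposition \ref{TU} gives for each $i\in F''$ some $g^i\in\Gamma$
with $g^i_i\neq0$. Given a move $g$ of $F''$, let $z:=\sum_i|g_i|g^i$. If $x_i$ is at its lower
bound in $P''$, then all members of $\Gamma$ are nonnegative in coordinate $i$, and so
$z_i+g_i\geq0$. Upper bounds are symmetric. Hence all circuits conformal to $z+g$ lie in $\Gamma$.
So $z+g$ is a sum of at most $D^2+D$ members of $\Gamma$, while $z$ is a sum of at most $D$.
\end{proof}

The last tool combines ellipsoidal rounding \cite{GLS}, Kannan's algorithms for shortest
vectors and Korkin--Zolotarev bases \cite{Kan}, and the transference bound for such
bases \cite{LLS}.

\begin{proposition}\label{Lattice}{\bf (\cite{GLS,Kan,LLS}).}
In a space of positive dimension less than $D$, let $Q$ be a full-dimensional polytope, given as a
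projection of a rational polyhedron, and let a rational lattice of full rank be given. In time
$D^{O(D)}\cdot\poly$ we can compute a point $o$ and an ellipsoid $\cE=-\cE$ with
$o+\cE\subseteq Q\subseteq o+D^2\cE$, a nonzero vector $\phi$ of the dual lattice minimizing
$\|\phi\|_*:=\max_\cE\phi$, and a lattice basis $(q_i)$ with $\|q_i\|_\cE\leq D^2/\|\phi\|_*$.
\end{proposition}

\step{The search tree.}
We now describe the algorithm of Theorem \ref{Core}, assuming $P\neq\emptyset$.
With an absolute integer constant $C$, to be chosen in the proof of Lemma \ref{Interior}, put
$$K:=p^{C\tau}\ ,\qquad J:=2DK^2\ ,\qquad R:=pJ\ ,\qquad \nu_0:=Rp^{3\tau}\ .$$
A {\em node} consists of the following data:
\begin{itemize}
\item
a set $F$ of free variables, and a section $P_F$ obtained from $P$ by fixing all other variables;
\item
an integer matrix $M$ which contains the rows of $B$ and satisfies $MV_F=0$;
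\item
a finite set $Y$ of {\em targets}, and an integer {\em scale} $\nu\geq\nu_0$.
\end{itemize}
We write $\Lambda:=p\nu$. At the root all variables are free, $M=B$, $Y=\{b\}$ and $\nu=\nu_0$.
The {\em potential} of a node is
$$\psi\ :=\ 2\delta(F)-\dim ML_F\ .$$
By Lemma \ref{Moves}(3) we have $0\leq\psi\leq2D-2$, and shrinking $F$ lowers $\psi$ at least as
much as it lowers $\delta$. The potential will drop from every node to its children, so the depth
$j$ of a node is at most $2D-2$. The {\em weight} of a node is the cardinality
$$\omega(Y)\ :=\ \#\big(Y+MW_F(k)\big)\ ,\qquad\mbox{where}\quad k:=4D^2(2D-j)\nu\ .$$

For the analysis, fix a solution $x^*$ if there is one. A node is {\em good} if:
\begin{itemize}
\item[(G1)]
whenever $x\in P_F$ is integer and $x^*-x$ is written as a sum of moves conformal to it,
at most $(j+1)\nu$ of these moves are not supported on $F$;
\item[(G2)]
some integer $x'\in P_F$ satisfies $|x'-x^*|\leq2D^2\nu$ and $Mx'\in Y$.
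\end{itemize}
The root is good. Let $P^*$ be obtained from $P$ by fixing the variables outside $F$ at their
values in $x^*$. At a good node, the bounds of $P^*$ and $P_F$ differ by at most $4D^2\nu$.

A {\em restriction} of a node is a child with a section $P_{F'}\subseteq P_F$, the same $M$,
a scale $\nu'\geq\nu$, and the targets $Y':=Y+MW_F(4D^2\nu')$. It is {\em fine} if $\nu'=\nu$.
It is {\em coarse} if $\nu'=p^6\nu$ and $\delta(F')\leq\delta(F)-\tau$. Only coarse restrictions
will change the scale, and a branch has at most $D/\tau\leq\tau$ of them. So always
$$\Lambda\ =\ p^{O(\tau)}\ .$$
The weight of a restriction is at most $\#(Y+MW_F(k\nu'/\nu))$. Thus a fine restriction does not
increase the weight, and by Lemma \ref{Moves}(1) a coarse one multiplies it by at most $p^{7D}$.

A restriction of a good node is good as soon as it satisfies (G1). Indeed, take an integer
$x\in P_{F'}$, decompose $x^*-x$ conformally, and add to $x$ the moves supported on $F'$.
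This gives $x''\in P_{F'}$ with $|x''-x^*|\leq2D^2\nu'$, and then $x''-x'\in W_F(4D^2\nu')$.
For a coarse restriction, (G1) holds whenever some $\bar x\in P_{F'}$ satisfies
\begin{equation}\label{Coarse}
\sum_{i\notin F'}|x^*_i-\bar x_i|\ \leq\ p^6\nu\ ,
\end{equation}
since each move counted in (G1) contributes at least $1$ to this sum.

Each node is processed in five steps.

\step{Step 1: clustering the targets.}
Delete from $Y$ every $y$ which is not in $MP_F$ or is not the image of an integer point of the
affine space $P_F+L_F$. This preserves (G2). Split the rest by ball growing \cite{AP},
as follows. Pick $y\in Y$, let $Y_i:=Y\cap(y+MW_F(2ik))$, and take the first $i\geq0$ with
$\omega(Y_{i+1})\leq p\,\omega(Y_i)$. Make $Y_{i+1}$ a part, delete it from $Y$, and repeat
until $Y$ is empty.

The sets $Y_i+MW_F(k)$ arising from different parts are disjoint. So the total weight of the
parts is at most $p$ times the weight of the node. By Lemma \ref{Moves}(1) we have
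$\omega(Y_{2D})\leq(p(4D+1))^D\omega(Y_0)<p^{2D}\omega(Y_0)$, so $i<2D$.
The remaining steps are applied to each part separately, and a good node has a good part.
So from now on
\begin{equation}\label{Cluster}
y\in Y\subseteq y+MW_F(32D^4\nu)\ .
\end{equation}
At a good node, (G2) and \eqref{Cluster} give an integer point $x^0\in P_F+L_F$ with
\begin{equation}\label{Anchor}
Mx^0=y\ ,\qquad |x^0-x^*|\leq34D^5\nu\ .
\end{equation}

\step{Step 2: removing scarce moves.}
Choose an integer $\bar x\in P_F$ and run $\Lambda$ rounds of reserving in $P_F$ at $\bar x$.
Let $F'$ be the set of variables which are not constant on the resulting section, and compute a
complement $h_1,\dots,h_\rho$ of $F'$. If $\rho<\tau$, go to Step 3. Otherwise the only child is
the coarse restriction which fixes the variables of $F\setminus F'$ as in $\bar x$.

If the node is good then so is this child. Indeed, by Lemmas \ref{Exchange} and \ref{Reserve}(1),
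the point $x'$ of (G2) is within $D^3\Lambda$ of a point which agrees with $\bar x$ outside $F'$.
This gives \eqref{Coarse}.

\step{Step 3: appending a flat direction.}
Write $V:=V_F$ and $U:=L_F\cap\ker M\supseteq V$. Let $\pi$ be the projection
$\R^N\rightarrow\R^N/V$, let $\Omega:=\{v\in L_F:|v|\leq1\}$, and put
$$Q\ :=\ \{x\in P_F+\Lambda\Omega\ :\ Mx=y\}\ .$$
Since $y\in MP_F$, the polytope $Q$ contains a translate of $\Lambda(\Omega\cap U)$.
If $U\neq V$, apply Proposition \ref{Lattice} to $\pi Q$, within its affine hull,
and to the lattice $\pi(U\cap\Z^N)$. If $U=V$ or $\|\phi\|_*>R\Lambda$, go to Step 4.

Otherwise, view $\phi$ as a functional on $U$ and extend it to an integer row vector. This is
possible because $U\cap\Z^N$ is a direct summand of $\Z^N$. Append this row to $M$ to get $M'$.
The only child has the same $P_F$ and $\nu$, the matrix $M'$, and as targets all integer vectors
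$(y',a)\in M'P_F$ with $y'\in Y$. We have $M'V=0$, the potential drops by one,
and goodness is preserved.

The width of $\phi$ on $Q$ is at most $2D^2R\Lambda$. We claim that the weight is multiplied by at
most $pR\Lambda=p^{O(\tau)}$. Each vector counted in the new weight has the form $M'(x+v)$ with
$x\in P_F$, $Mx\in Y$ and $v\in W_F(k)$. Fix the value of $M(x+v)$, and by \eqref{Cluster}
write it as $y+Mv'$ with $v'\in W_F(32D^4\nu+k)$. Then $x+v-v'\in Q$, so $\phi(x+v)$ takes
at most $2D^2R\Lambda+1$ values, as claimed.

The new row can be kept short. On $U$ we have $|\phi v|\leq pR|v|$, so linear programming
gives a real extension with entries at most $pR$ in absolute value. It differs from the integer
extension by a real combination of rows of $M$, rows of $T$, and unit vectors outside $F$.
Subtract from the integer extension this combination with its coefficients rounded down. Then the
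largest column norm of $M'$ is at most twice that of $M$ plus $pR+D$. So all matrices in the
tree have length polynomial in $D$ and the input.

\step{Step 4: direct search.}
We now have $\|q_i\|_\cE\leq D^2/(R\Lambda)$ for all $i$. Take a grid of at most $(p\Lambda)^D$
points which comes within $\cE$-distance $1/(4\Lambda)$ of every point of $o+2D^2\cE$.
Let $X$ consist of the points $\pi x$, with $x\in P_F+L_F$ integer and $Mx=y$, which differ
from a grid point by $\sum t_iq_i$ with all $|t_i|\leq K$. If $U=V$, then $X$ is the
single point $\pi Q$.

For each element of $X+\pi W_F(\Lambda)$, compute the lexicographically smallest point of $P_F$
which $\pi$ maps to it, if there is one. Whenever this point is integer, look for a solution
within distance $\Lambda$ of it. This is done by dynamic programming over the variables, recording
the norm used and the partial sums of the changes under $B$ and under the current block of $T$.
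If a solution is found, the whole algorithm stops. Otherwise go to Step 5.
By Lemma \ref{Moves}(1), this step takes time $p^{O(\tau D)}\cdot\poly$.

\vskip.2cm
The next lemma says that a failure of this search places $x^*$ near the boundary. Define
$$\sigma^*(\theta)\ :=\ \max_{x\in P^*}\theta M(x-x^*)\ \geq\ 0\ .$$

\begin{lemma}\label{Interior}
If Step 4 is carried out at a good node and finds no solution, then some $\theta^*$ satisfies
$\|\theta^*\|_F=1$ and $\sigma^*(\theta^*)\leq R$.
\end{lemma}

\begin{proof}
Suppose that $\sigma^*(\theta)\geq R\|\theta\|_F$ for all $\theta$. We show that Step 4 succeeds.

Run $J$ rounds of reserving in $P^*$ at $x^*$. Let $x^*+G$ be the resulting section, $\Gamma$ its
available moves, and $F^*$ its nonconstant variables. By Proposition \ref{TU}, the set $G$ lies in
the span of $\Gamma$, and its integer points are sums of members of $\Gamma$.
By Lemma \ref{Exchange}, each point of $P^*$ is within $D^3J\leq R/2$ of $x^*+G$. So
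$\max_{v\in G}\theta Mv\geq\frac R2\|\theta\|_F$ for all $\theta$, and by separation
\begin{equation}\label{Deep}
MG\ \supseteq\ \tfrac R2\,M\Omega\ .
\end{equation}
The bounds of $P_F$ and $x^*+G$ differ by at most $5D^2\nu$, so each point of either section
is within $5D^3\nu$ of the other. Together with \eqref{Anchor} this gives
\begin{equation}\label{Fiber}
x^0\in Q\ ,\qquad Q-x^0\ \subseteq\ G+2\Lambda\Omega\ .
\end{equation}

Let $\cL:=L_F\cap\Z^N$, and let $\cL'$ be its sublattice generated by $\Gamma$ and $V\cap\Z^N$.
The {\em length} of $v\in\cL'$ is the least number of terms in a signed sum of members
of $\Gamma$ congruent to $v$ modulo $V$.

\vskip.2cm\noindent
{\em Claim. The index $I$ of $\cL'$ in $\cL$ is at most $K$, and each vector of
$\cL'\cap(V+p\Omega)$ has length at most $K$.}

\vskip.2cm
We prove the claim in three stages. First we show that each move of the set $F'$ of Step 2 lies in
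$\cL'$ and has length at most $9D^5$. Any two points of $P_F$ differ by at most $10D^3\nu$ in total
on the variables of $F\setminus F^*$. Suppose that each of the $\Lambda$ rounds of Step 2 contains a
move not supported on $F^*$. Let $\epsilon$ have independent random signs on $F\setminus F^*$ and
zeros elsewhere. Each such move $g$ has $\epsilon g\geq1$ with probability at least $1/4$. So for
some $\epsilon$, some subsum $z$ has $\epsilon z\geq\Lambda/4>10D^3\nu$. This is impossible, as both
$\bar x$ and $\bar x+z$ lie in $P_F$. Hence some round of Step 2 consists of moves of $F^*$.
Now apply parts (3) and (2) of Lemma \ref{Reserve} to the rounds of Step 2, and then part (3)
to the rounds in $P^*$. This gives length at most $3D^2\cdot D\cdot3D^2$.

Second, we show that each $v\in\cL\cap(V+p\Omega)$ differs from a vector of $\cL$ of norm
$p^{O(1)}$ by an integer combination of short relations. Fix a basis of $\cL$ consisting of
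fundamental circuits, and a maximal dissociated set $H$ of moves of $F$. Let
$\chi:L_F\rightarrow\R^H$ be the linear map sending each basis circuit to its coefficient vector
in \eqref{Span}. Then $|\chi(z)|\leq D|z|$, and for $z\in\cL$ the vector $z-\sum_h\chi_h(z)h$ is an
integer combination of short relations. Choose $w\in p\Omega$ with $v-w\in V$. Write
$\chi(v-w)=\sum\lambda_i\chi(v_i)$ using fewer than $D$ short relations $v_i$, and put
$z:=v-\sum\lfloor\lambda_i\rfloor v_i$. Then $|\chi(z)|\leq D(p+2D^3)$, and $\sum_h\chi_h(z)h$ is
the required vector. In particular, $V\cap\Z^N$ is generated by vectors of norm $p^{O(1)}$.

Third, we use the complement $h_1,\dots,h_\rho$ from Step 2, where $\rho<\tau$. Let
$\gamma:L_F\rightarrow\R^\rho$ be the linear map sending each basis circuit to its
vector $\epsilon$ in Lemma \ref{Moves}(3). By the first stage, for $v\in\cL$,
\begin{equation}\label{Gamma}
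v-\sum_i\gamma_i(v)h_i\quad\mbox{lies in $\cL'$ and has length at most $p^2|v|$.}
\end{equation}
Let $\cR:=\{\mu\in\Z^\rho:\sum\mu_ih_i\in\cL'\}$, so that $\gamma(\cL')\subseteq\cR$ and
$\cL/\cL'\cong\Z^\rho/\cR$. With $e_i$ the unit vectors, we have
$\mu=\gamma(\sum\mu_ih_i)+\sum\mu_i(e_i-\gamma(h_i))$. So $\cR$ is generated by the vectors
$e_i-\gamma(h_i)$ together with the images under $\gamma$ of $\Gamma$ and of the above generators of
$V\cap\Z^N$. By \eqref{Gamma}, for each of these generators $\mu$, both $|\mu|$ and the length of
$\sum\mu_ih_i$ are $p^{O(1)}$.

Suppose that $\cR$ has rank less than $\rho$. Cramer's rule gives a nonzero integer vector
$\xi$ orthogonal to $\cR$ with entries $p^{O(\tau)}$. The functional $\phi':=\xi\gamma$ is integer on
$\cL$, vanishes on $V$ and on $G$, and is nonzero since $\phi'h_i=\xi_i$. For $C$ large,
$|\phi'v|\leq K|v|$, so by \eqref{Fiber} its width on $Q$ is at most $4K\Lambda\leq R\Lambda$.
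Since Step 3 sent us to Step 4, the functional $\phi'$ vanishes on $U$. Thus $\phi'=\theta M$ on
$L_F$ for some $\theta$, contradicting \eqref{Deep}.

So some $\rho$ of the generators span a sublattice $\cR_0\subseteq\cR$ of index $I_0=p^{O(\tau)}$
in $\Z^\rho$, and $I\leq I_0$. Each $\mu\in\cR$ differs from a vector of $\cR_0$ by a sum of fewer than
$I_0$ generators. By Cramer's rule, $\mu$ is therefore a signed sum of $p^{O(\tau)}(1+|\mu|)$
generators. Now let $v\in\cL'\cap(V+p\Omega)$. By the second stage we may assume $|v|=p^{O(1)}$.
Taking $\mu=\gamma(v)$ and using \eqref{Gamma}, we see that $v$ has length $p^{O(\tau)}$.
None of the implied constants depends on $C$, so the claim holds for a suitable $C$.

\vskip.2cm
We now prepare the moves reserved in $P^*$ to absorb a rounding error. Let $H'$ be a maximal
dissociated subset of $\Gamma$. Divide the $J$ rounds into $K$ groups of $2DK$ rounds, and in each
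group assign $2K$ rounds to each $h\in H'$. By Lemma \ref{Reserve}(2), a round assigned to $h$ has
two subsums $z^+,z^-$ with $B(z^+-z^-)=Bh$. Select $z^+$ in $K$ of these rounds and $z^-$ in the other
$K$. Since $I\leq K$, the pigeonhole principle gives a nonempty set of groups whose selected subsums
add up to a vector $z^0\in\cL'$. If $v$ has length at most $K$, then by \eqref{Span}
$Bv=\sum_{h\in H'}a_hBh$ with integers $|a_h|\leq K$. Changing selections in one of these groups, we
obtain
\begin{equation}\label{Absorb}
\mbox{a subsum $z$ of the reserved moves with $Bz=Bz^0-Bv$.}
\end{equation}

Next we find a suitable fractional point. As $|z^0|\leq R/4$, \eqref{Deep} gives $v^0\in G$ with
$Mv^0=-2Mz^0$. Put $a:=\frac12v^0+z^0\in U$. Since $x^*+\frac12v^0$ is within $5D^3\nu$ of $P_F$,
\eqref{Anchor} shows that $x^0+a\in Q$. Let $\varepsilon:=1/(2\Lambda)$. The set
$$\pi\big(x^0+a+\varepsilon(Q-x^0)\big)$$
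contains a translate of $\varepsilon\cE$ whose center lies in $o+2D^2\cE$. Take a grid point within
$\varepsilon/2$ of this center, and round it in the basis $(Iq_i)$ to a point $\pi(x^0+q)$ with
$q\in I(U\cap\Z^N)\subseteq\cL'$. The rounding moves it by at most
$D^3K/(R\Lambda)\leq\varepsilon/2$. So $\pi(x^0+q)$ lies both in $X$ and in the displayed set.
(If $U=V$, take $q=0$.) By \eqref{Fiber} we have
$\varepsilon(Q-x^0)\subseteq\varepsilon G+\Omega$, and by convexity
$\frac12v^0+\varepsilon G\subseteq G$. Hence there is $v\in G$ with
$$v+z^0-q\ \in\ V+\Omega\ .$$

This property depends only on $\pi v$. So we may assume that $x^*+v$ is lexicographically smallest
in its $\pi$-fiber in $x^*+G$. The edges of the $\pi$-fibers of sections are parallel to vectors of
minimal support in $V$. Hence, for small $\zeta>0$, the objective
$c^0:=-(1,\zeta,\zeta^2,\dots)$ is maximized on each such fiber exactly at its lexicographically
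smallest point. By linear programming duality, $x^*+v$ maximizes on $x^*+G$ some objective $c$ which
agrees with $c^0$ on $V$. Any maximizer of $c$ on any section is lexicographically smallest in its
fiber. In particular, $\pi$ is injective on the $c$-optimal face of $x^*+G$, so this face has
dimension less than $D$.

Write $x^*+v$ as an integer point of this face plus a positive combination of linearly independent
conformal circuits. These are parallel to the face, so there are fewer than $D$ of them.
Rounding their coefficients down gives an integer point $x^*+\bar v$ of the face with
$|\bar v-v|\leq D^2$. By the claim, $\bar v+z^0-q\in\cL'$ has length at most $K$. Since $Bq=0$,
\eqref{Absorb} gives a subsum $z$ with $Bz=-B\bar v$. By Lemma \ref{Reserve}(1),
$x^*+\bar v+z$ is a solution.

Finally, Lemma \ref{Exchange} gives an integer maximizer $x''$ of $c$ on $P_F$ within $5D^3\nu$ of
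$x^*+\bar v$. It is lexicographically smallest in its fiber and lies within $\Lambda$ of this
solution. Moreover,
$$x''-(x^0+q)\ =\ (x''-x^0-\bar v-z^0)+(\bar v+z^0-q)\ .$$
The first summand lies in $\cL$ and has norm at most $40D^5\nu$, and the second has length at most
$K$. So $\pi x''\in X+\pi W_F(\Lambda)$. Thus Step 4 examines $x''$ and finds a solution.
\end{proof}

The algorithm does not know $\sigma^*$, but it can evaluate
$$\sigma(\theta)\ :=\ \max_{x\in P_F}\theta(Mx-y)\ .$$
At a good node, the difference $f:=\sigma-\sigma^*$ satisfies
\begin{equation}\label{Lipschitz}
|f(\theta)-f(\theta')|\ \leq\ \Lambda\|\theta-\theta'\|_F\ .
\end{equation}
To see this, apply Lemma \ref{Exchange} to a maximizer of $\theta M$ on $P_F$ and a maximizer of
$\theta'M$ on $P^*$. The resulting $v$ gives $f(\theta)\leq\theta M(x^*-x^0-v)$ and
$f(\theta')\geq\theta'M(x^*-x^0-v)$, and $x^*-x^0-v\in\Lambda\Omega$.

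We fix variables by their reduced costs. Maximize $\theta Mx$ over $P_F$, and take an optimal basis,
with optimal point $\hat x$ and reduced costs $\bar c_i$ for $i\in F$. Then $\bar cv=\theta Mv$ on
$L_F$, and each nonzero $\bar c_i$ equals $\theta Mg$ for a fundamental circuit $g$. Also,
$\hat x_i=u_i$ if $\bar c_i>0$ and $\hat x_i=l_i$ if $\bar c_i<0$, and the slack of $x\in P_F$ is
$\sum|\bar c_i||x_i-\hat x_i|$. We say that $(\theta,\alpha)$ {\em freezes} the variables with
$|\bar c_i|>\alpha$, at the values $\hat x_i$. The set $F'$ of the remaining variables satisfies
$\|\theta\|_{F'}\leq D\alpha$.

\step{Step 5: locating a supporting functional.}
Let $\eta:=p^{-3}$. We process {\em cells}, where a cell of level $\ell$ is a polyhedron of vectors
$\theta$ of $\|\cdot\|_F$-diameter at most $2\eta^\ell$. The only cell of level $0$ is
$\{\theta:\|\theta\|_F\leq1\}$. A nonempty cell $\Theta$ of level $\ell$ is treated as follows.
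\begin{itemize}
\item[(a)]
Round $\min_\Theta\sigma$ up to a multiple $\sigma_0$ of $\Lambda\eta^\ell$. Keep in $\Theta$ only
the vectors with $\sigma(\theta)\leq\sigma_0+3\Lambda\eta^\ell$.
\item[(b)]
If $\ell\geq1$, pick $\theta\in\Theta$, and discard the cell if $\|\theta\|_F<1/2$.
Otherwise put $\alpha:=p^2\eta^\ell$, and test whether some move $g$ of $F$ satisfies
\begin{equation}\label{Gap}
\alpha/(2D)\ <\ |\theta Mg|\ \leq\ \alpha\ .
\end{equation}
If none does, create the fine restriction which fixes the variables frozen by $(\theta,\alpha)$,
and leave this cell.
\item[(c)]
Put $\alpha':=\eta^{\ell+1}/p$ and $\hat F:=F$. While some $\theta'\in\Theta$ has
$\|\theta'\|_{\hat F}>D^2\alpha'$, delete from $\hat F$ the variables frozen by $(\theta',\alpha')$,
and record for each deleted variable its value $\hat x_i$. Freezing is always computed in $P_F$.
Then compute a complement $\hat h_1,\dots,\hat h_{\hat\rho}$ of $\hat F$.
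\item[(d)]
If $\hat\rho\geq\tau$ or $\ell=\tau$, find an integer $\bar x\in P_F$ minimizing
$\sum_{i\in F\setminus\hat F}|x_i-\hat x_i|$, which is an affine function on $P_F$. Create the coarse
restriction which fixes the variables of $F\setminus\hat F$ as in $\bar x$, and leave this cell.
\item[(e)]
Cut $\Theta$ into cells of level $\ell+1$, by confining each $\theta M\hat h_i$ to an
interval between consecutive multiples of $\eta^{\ell+1}/D$.
\end{itemize}
By Lemma \ref{Moves}(3), the cells in (e) have diameter at most
$\eta^{\ell+1}+2D^3\alpha'\leq2\eta^{\ell+1}$, as required. At most $(2D/\eta+2)^\tau\leq p^{4\tau}$ of
them are nonempty. By Lemma \ref{Moves}(2), each pass of the loop in (c) lowers $\delta(\hat F)$, so
there are fewer than $D$ passes. Upper bounds on $\sigma$ are expressed by linear programming
duality, so all tests are linear programs of size $2^{O(D)}\cdot\poly$.

\begin{lemma}\label{Boundary}
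A child created in (b) at level $\ell$ lowers $\delta$ by at least $\ell$, and a child created in (d)
lowers $\delta$ by at least $\tau$. If the node is good, then Step 5 creates a good child.
\end{lemma}

\begin{proof}
Consider the vector $\theta$ picked in a cell of level $\ell\geq1$ which is not discarded.
Some move $g_0$ has $|\theta Mg_0|\geq1/2$. For $1\leq i<\ell$, the ancestor cell of level $i$ yielded a
move $g_i$ satisfying \eqref{Gap}, for a vector within $2\eta^i$ of $\theta$. Hence
$$\eta^i\ \leq\ |\theta Mg_i|\ \leq\ 2p^2\eta^i\ =\ 2\eta^{i-1}/p\ .$$
If the cell creates a child with free set $F'$, then $\|\theta\|_{F'}\leq\eta^{\ell-1}/p$.
In (b) this holds because the remaining reduced costs are at most $\alpha/(2D)$ in absolute value,
and in (d) because the loop has ended. So Lemma \ref{Moves}(2), applied to $g_0,\dots,g_{\ell-1}$,
shows that $\delta$ drops by at least $\ell$. The remaining case $\hat\rho\geq\tau$ is
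Lemma \ref{Moves}(3).

Now let the node be good, and take $\theta^*$ from Lemma \ref{Interior}. Suppose that $\theta^*$ lies
in a cell $\Theta$ of level $\ell\leq\tau$, as it does for $\ell=0$. By \eqref{Lipschitz}, $f$ stays
within $2\Lambda\eta^\ell$ of $f(\theta^*)$ on $\Theta$. Since $\sigma^*\geq0$ and
$\sigma^*(\theta^*)\leq R\leq\Lambda\eta^\ell$, we get
$$f(\theta^*)-2\Lambda\eta^\ell\ \leq\ \min_\Theta\sigma\ \leq\ \sigma(\theta^*)\ \leq\
f(\theta^*)+\Lambda\eta^\ell\ .$$
So $\theta^*$ survives (a), and every surviving $\theta$ satisfies
\begin{equation}\label{Slack}
\sigma^*(\theta)\ \leq\ 7\Lambda\eta^\ell\ .
\end{equation}
The cell is not discarded, since $\|\theta^*\|_F=1$. Following $\theta^*$ through (e), we reach a cell
which satisfies \eqref{Slack} and creates a child. We show that this child is good.

Suppose that it is created in (b). Let $x\in P_{F'}$ be integer, and write $x^*-x$ as a sum of
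conformal moves. At most $(j+1)\nu$ of them are not supported on $F$. Consider one which is supported
on $F$ but not on $F'$. In each frozen coordinate where it is nonzero, it points away from the bound
$\hat x_i$, and so contributes less than $-\alpha$ to its value under $\bar c$. Its other coordinates
contribute at most $\alpha/2$ in total. So its value under $\theta M$ is less than $-\alpha/2$.
Subtracting all such moves from $x^*$ gives a point of $P^*$. By \eqref{Slack}, their number is at
most $14\Lambda\eta^\ell/\alpha\leq\nu$. This proves (G1) at depth $j+1$.

Suppose that it is created in (d). For each $\theta'$ used in (c), Lemma \ref{Exchange} and
\eqref{Slack} give a point of $P_F$ within $4D^3\nu$ of $x^*$ whose slack is at most
$7\Lambda\eta^\ell$. So the sum of $|x^*_i-\hat x_i|$ over the variables deleted in this pass is at most
$4D^3\nu+7\Lambda\eta^\ell/\alpha'\leq8p^5\nu$. Over all of $F\setminus\hat F$ it is at most $8Dp^5\nu$.
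Comparing $\bar x$ with the point $x'$ of (G2) gives
$\sum_{i\in F\setminus\hat F}|\bar x_i-\hat x_i|\leq8Dp^5\nu+2D^2\nu$. The variables outside $F$
contribute at most $2D^2\nu$ to \eqref{Coarse}, which therefore holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Core}]
The algorithm outputs only solutions. The potential drops along every edge of the tree, by Steps 2
and 3 and Lemma \ref{Boundary}. If a solution exists then the root is good, and every good node either
finds a solution or has a good child. So the algorithm is correct.

Consider one part produced by Step 1, and those of its children whose potential is smaller by
exactly $a\geq1$. Steps 2 and 3 create a single child. By Lemma \ref{Boundary}, children from Step 5
come from cells of level at most $a$, so there are $p^{O(\tau a)}$ of them. Each child has at most
$p^{O(\tau a)}$ times the weight of the part; for coarse restrictions this holds because
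$a\geq\tau$ and so $D\leq\tau a$. Step 1 itself costs a factor $p$. Hence, for a large absolute
constant $C'$, the sum of
$$\omega(Y)\cdot p^{C'\tau\psi}$$
over the children of a node is at most the value of this quantity at the node.

At the root this value is $p^{O(\tau D)}$, by Lemma \ref{Moves}(1). The depth is less than $2D$, so the
total weight of all nodes is $p^{O(\tau D)}$. Every node is created with a target, so this also bounds
the number of nodes. The work at a node is polynomial in its weight, in $p^{\tau D}$ and in the length of
the input. Since $p^{O(\tau D)}=2^{O(D^{3/2}\log D)}$, the theorem follows.
\end{proof}

To pass to huge programs we merge all bricks of one type, as in \cite{Onn2}. This rests on the
integer decomposition property of totally unimodular systems \cite{BT}. The bound $d+1$ is known
as well \cite{GR}, and we include the short argument.

\begin{proof}[Proof of Theorem \ref{NFold}]
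In any feasible solution, the sums $x^k\in\Z^d$ of the bricks of each type satisfy
\begin{equation}\label{Merged}
\sum_{k=1}^tA_1x^k=b^0\ ,\qquad A_2x^k=n_kb^k\ ,\qquad n_kl^k\leq x^k\leq n_ku^k\ ,
\end{equation}
and the cost is $\sum w^kx^k$. Using a bounded slack variable, an upper bound on the cost becomes
one more linking equation. The resulting system has the form of Theorem \ref{Core}, with
$D=O(\kappa)$. So binary search finds a cheapest integer solution of \eqref{Merged}, or shows that
there is none, within the stated time.

It remains to split $x^k$ into $n_k$ bricks. The point $a:=x^k/n_k$ lies in the polytope defining
$S^k$. If $a$ is integer, use it $n_k$ times. Otherwise, by total unimodularity, we can find
$z\in S^k$ with $\lfloor a\rfloor\leq z\leq\lceil a\rceil$. The number $n':=n_k\|a-z\|_\infty$ is an
integer strictly between $0$ and $n_k$. Use the brick $z$ exactly $n_k-n'$ times. The remaining $n'$
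bricks must have the average $z+(a-z)/\|a-z\|_\infty$. This point lies between $\lfloor a\rfloor$ and
$\lceil a\rceil$, belongs to the same polytope, and has more integer coordinates than $a$.
Repeating, we finish with at most $d+1$ distinct bricks.
\end{proof}

We can now return to tables.

\begin{proof}[Proof of Theorem \ref{Tables}]
Use the encoding of \cite{Onn1}. The bricks are the layers, $A_1$ is the identity matrix of order
$lm$, and $A_2$ is the vertex-edge incidence matrix of $K_{l,m}$, which is totally unimodular.
Take $b^0=g$, $b^k=(f^k,e^k)$ and $w^k=0$, and bound each entry of a layer of type $k$ between $0$ and
$\sum_if^k_i$. Then $r=d=lm$, $s=l+m$ and $\Delta=1$. So $\kappa=O(lm\log(lm))$, and
Theorem \ref{NFold} applies.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{ILP} and \ref{Multiway}]
For the first, apply Theorem \ref{NFold} with $t=n_1=1$, $A_1=A$, $A_2=0$ and $w^1=0$.
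For the second, let the columns of $A_1$ be all $(\beta+1)^d\leq2^\kappa$ vectors in
$\{0,\dots,\beta\}^d$, and let $A_2$ be a row of ones with right-hand side $1$. All lower bounds and
costs are $0$. For each type, give a variable the upper bound $1$ if its column is a layer of that
type, and $0$ otherwise. Let $b^0$ consist of the line-sums across the layers, and apply
Theorem \ref{NFold} with $r=d$, $s=1$ and $\Delta=\beta$.
\end{proof}

\end{document}
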